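\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbf E}
\newcommand{\F}{\mathcal F}
\newcommand{\PP}{\mathcal P}
\newcommand{\NN}{\mathcal N}
\newcommand{\DD}{\mathcal D}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title{Homogenization of non-symmetric nonlocal equations in space-time random media. Edwards--Wilkinson and KPZ approximations.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
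We consider non-symmetric convolution type evolution equations, and convection-diffusion equations, in a medium that is random both in space and in time. The medium evolves by a local Markov dynamics with a spectral gap. It need not be periodic, independent in time or weakly disordered. In every dimension we prove that the deviation of the solution from its mean, divided by $\eps^{d/2}$, converges in law to the solution of a heat equation with additive space-time white noise. In dimension one we prove that at distance of order $t^{3/4}$ from the front the noise becomes multiplicative, so that the logarithm of the solution converges to the solution of the KPZ equation. For symmetric operators this happens at distance $t^{7/8}$.
\end{abstract}

\section{Introduction}

This paper is about the random fluctuations, as $\eps\to0$, of solutions to
\begin{equation}\label{nonloc}
\partial_tu^\eps(x,t)=\frac1{\eps^{d+2}}\int_{\R^d}a\Big(\frac{x-y}\eps\Big)\Lambda\Big(\frac x\eps,\frac y\eps,\frac t{\eps^2}\Big)\big(u^\eps(y,t)-u^\eps(x,t)\big)dy
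\end{equation}
and to its local counterpart
\begin{equation}\label{loc}
\partial_tu^\eps=\dv\Big(\mathsf a\Big(\frac x\eps,\frac t{\eps^2}\Big)\nabla u^\eps\Big)+\frac1\eps\,\mathsf b\Big(\frac x\eps,\frac t{\eps^2}\Big)\cdot\nabla u^\eps .
\end{equation}
The coefficients are random, stationary and correlated in all variables. The kernel need not be symmetric, and $\mathsf b$ need not be divergence free. The first equation models dispersal in a changing habitat, and the second a tracer in a compressible flow.

Piatnitski and Zhizhina homogenized convolution type operators in periodic media \cite{PZ17}, in static symmetric random media \cite{PZ20}, and in media periodic in space and random in time \cite{PZ23}. In the last setting a non-symmetric kernel produces a finite-dimensional noise in the limit equation. When this noise is absent, Kleptsyna, Piatnitski and Popier \cite{KPP26} found the next term: it has order $\eps$ and solves a linear stochastic partial differential equation (SPDE). Their work continues \cite{KPP15}, which treats differential operators. These diffusion approximations depend on the compactness of the periodicity cell, which provides a bounded invariant density and stationary correctors.

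Without periodicity, fluctuations are well understood in two situations. The first is that of static equations in divergence form \cite{GM16,DGO20}; for error estimates with time-dependent coefficients see \cite{ABM18,GX26}. The second is that of media \emph{independent in time}. There Gaussian fluctuations of Edwards--Wilkinson type were obtained in \cite{BMP07,BRS06,Yu16,KLM25} and, in all dimensions and in great generality, by Drillick and Parekh \cite{DP25}. For $d=1$, Le Doussal and Thiery \cite{LT17} and Barraquand and Le Doussal \cite{BL20} predicted that the tail of a diffusion in a random medium is governed by the Kardar--Parisi--Zhang (KPZ) equation. This was proved by Das, Drillick and Parekh \cite{DDP24} and by Parekh \cite{Par24}, again for media independent in time.

Independence makes the averaged motion of several particles a Markov chain, and this structure is lost once the medium has memory. For such media there are limit theorems for the position of the particle, for instance under uniform mixing \cite{DL09,RV13}, for weak coupling \cite{ABF18}, and in dimension one \cite{BHT20}. We know of no Edwards--Wilkinson or KPZ limit for non-symmetric operators in a medium with temporal correlations and disorder of arbitrary strength.

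\medskip
We prove both limits for the media described in Section \ref{s:setup}, which include stochastic Ising models and kinetically constrained models with a spectral gap. In Section \ref{s:bulk} we show that, in every dimension and in a moving frame, $\eps^{-d/2}(u^\eps-\E u^\eps)$ converges in law to the solution of
\[
dV=\dv(\Theta\nabla V)\,dt+\nabla u^0\cdot A\,dW,
\]
where $u^0$ is the homogenized solution and $W$ is a space-time white noise (Theorem \ref{t:bulk}). In Section \ref{s:tail} we take $d=1$ and show that the tail of the solution converges to the solution of
\[
d\ZZ=\Theta\,\partial_x^2\ZZ\,dt+A\ZZ\,dW
\]
with the same constants (Theorem \ref{t:tail}). For symmetric operators $A=0$, and this equation appears further out in the tail with another constant (Section \ref{s:sym}, Theorem \ref{t:sym}).

The proofs rest on one observation. After $n$ units of time the solution and its increments are dominated by deterministic averages of their earlier values, of total weight polynomial in $n$, while the medium forgets its state exponentially fast. So they cannot be strongly correlated with the present state of the medium. This gives an energy estimate that needs no symmetry, and then a two-scale approximation of the noise.

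Several tools are borrowed. We combine a Doeblin--Fortet inequality with a minorization as in \cite{HM11}, and use Nagaev's method of twisted transfer operators. A site-by-site martingale decomposition was used for effective conductances in \cite{BSW14}. The principle that a single stationary field drives all fluctuations comes from \cite{DGO20}. Deriving a discrete SPDE for an exponentially tilted quantity follows \cite{BG97,DDP24}.

Our conditions on the kernel and the medium are not weaker than those of \cite{KPP26}: we need exponential tails and a Markov structure. We also do not identify the next term in Theorem \ref{t:bulk} when $A=0$.

\section{The setup}\label{s:setup}

Put $Q=[0,1)^d$ and $Q_z=z+Q$. The medium is built from i.i.d.\ random elements $\zeta_{k,z}$, $(k,z)\in\Z\times\Z^d$, and from states $\eta_k$, $k\in\Z$, in a standard Borel space on which $\Z^d$ acts by translations. Write $\zeta_k=(\zeta_{k,z})_z$ and $\F_k=\sigma(\eta_j,\zeta_{j-1}:j\le k)$. We assume that $\zeta_k$ is independent of $\F_k$ and that
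\[
\eta_{k+1}=\Phi(\eta_k,\zeta_k),\qquad \Lambda(x,y,k+r)=\boldsymbol\Lambda(x,y,r,\eta_k,\zeta_k),\quad 0\le r<1 .
\]
The measurable maps $\Phi$ and $\boldsymbol\Lambda$ commute with integer translations of space. The law of $\eta_k$ is translation invariant and does not depend on $k$. Thus $\Z^{d+1}$ acts on the canonical probability space $\Omega$ by measure preserving shifts $\tau_{k,z}$. The translate of a random function $f$ is $f_{k,z}(x,\omega)=f(x-z,\tau_{k,z}\omega)$.

The letters $c,C$ denote positive constants that may change from line to line. Our hypotheses are as follows.
\begin{itemize}
\item[{\bf H1}] $0\le a(z)\le Ce^{-c|z|}$ and $\int a=1$.
\item[{\bf H2}] $0<\Lambda^-\le\Lambda\le\Lambda^+$.
\item[{\bf H3}] The maximal correlation $\rho(n)$ between square integrable functions of $\eta_0$ and of $\eta_n$ satisfies $\rho(n)\le Ce^{-cn}$.
\item[{\bf H4}] Let $\Lambda'$ be obtained by replacing $\zeta_{0,0}$ with an independent copy and recomputing $\eta_1,\eta_2,\dots$. The probability that $\Lambda'(x,y,s)\ne\Lambda(x,y,s)$ for some $s\in[0,t]$ and some $|x|,|y|\ge r$ is at most $Ce^{Ct-cr}$.
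\end{itemize}
Since $\rho$ is submultiplicative, {\bf H3} is equivalent to the summability of $\rho$. Condition {\bf H4} is a finite speed of propagation. For Equation \eqref{loc}, the pair $(\mathsf a,\mathsf b)$ is generated by the medium in the same way and replaces $\Lambda$ in {\bf H4}. In that case {\bf H1} and {\bf H2} mean that $\mathsf a$ and $\mathsf b$ are bounded and $\mathsf a$ is uniformly elliptic. All theorems below cover both equations.

\begin{remark}
Conditions {\bf H3} and {\bf H4} hold for any finite-range function of space-time i.i.d.\ noise, with $\eta_k=(\zeta_{k-1},\dots,\zeta_{k-m})$. They also hold for local functions of a stationary, translation invariant spin system with bounded finite-range rates and an $L^2$ spectral gap. Here $\zeta_{k,z}$ lists the clocks and coins of the graphical construction at $z$ during $[k,k+1)$. See \cite{Lig85,CMRT08} for examples.
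\end{remark}

We mostly work in microscopic variables, $u^\eps(x,t)=u(x/\eps,t/\eps^2)$, and write $u_k=u(\cdot,k)$. Let $U_{s,t}(x,dy)$ be the Markov kernel for which $u(\cdot,t)=U_{s,t}u(\cdot,s)$. Let $U^*_{s,t}$ be its adjoint with respect to Lebesgue measure, and $U'_{s,t}$ the kernel of the medium modified as in {\bf H4}. The theorems use the form of the equation only through the next lemma, which is proved in the Appendix.

\begin{lemma}\label{l:K}
{\rm(K1)} There are deterministic measures $K_t$ such that $U_{s,s+t}(x,x+dy)\le K_t(dy)$ and $\int e^{c|y|}K_t(dy)\le Ce^{Ct}$. For integer $n\ge1$ one can take
\[
K_n=e^{-cn}\delta_0+C\min\{1,e^{Cn-c|y|}\}\,dy .
\]
{\rm(K2)} There are $p\in(0,1)$ and $z_0\in\Z^d$ such that $U_{k,k+1}(x,x+dy)\ge p\,q(y)dy$, where $q$ is the uniform probability density on $z_0+[-4,4]^d$.

\noindent{\rm(K3)} For $0\le s\le t$ we have $\E\iint e^{c(|x|+|y|)}|U_{s,t}-U'_{s,t}|(x,dy)\,dx\le Ce^{Ct}$.
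\end{lemma}

The Fourier transform in space is $\hat f(\theta)=\int e^{-i\theta\cdot x}f\,dx$. We fix $T>0$ and put $N=T/\eps^2$.

\section{The bulk case}\label{s:bulk}

\begin{theorem}\label{t:bulk}
Assume {\bf H1}--{\bf H4}. There exist a vector $\beta$, a positive definite matrix $\Theta$ and a symmetric positive semi-definite matrix $A$ with the following property. Let $u^\eps(\cdot,0)=\imath$ be a Schwartz function, and let $u^0$ solve $\partial_tu^0=\dv(\Theta\nabla u^0)$ with $u^0(\cdot,0)=\imath$. Then
\begin{equation}\label{meanrate}
\big\|\E u^\eps(x+\beta t/\eps,t)-u^0(x,t)\big\|_{L^2(\R^d\times(0,T))}\le C\eps .
\end{equation}
Moreover, for every $s\ge0$ with $s>\frac d2-1$, the field
\[
V^\eps(x,t)=\eps^{-d/2}\,(u^\eps-\E u^\eps)(x+\beta t/\eps,t)
\]
converges in law in $L^2(0,T;H^{-s}(\R^d))$ to the mild solution of
\begin{equation}\label{EW}
dV=\dv(\Theta\nabla V)\,dt+\nabla u^0\cdot A\,dW,\qquad V(\cdot,0)=0,
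\end{equation}
where $dW$ is an $\R^d$-valued space-time white noise.
\end{theorem}

The coefficients are defined in \eqref{psi} and \eqref{Xi}. Proposition \ref{p:nonzero} shows that $A\ne0$ in general. For $d=1$ the convergence is strong in $L^2$, and $\E u^\eps$ can be replaced with the homogenized solution. For $d\ge2$ and $A\nabla u^0\not\equiv0$ the range of $s$ is optimal, since $\int_0^T\E|\hat V(\xi,t)|^2dt\asymp|\xi|^{-2}$ at infinity.

\subsection{The averaged evolution}

Call a random function $f$ stationary if $f_{0,z}=f$ for all $z$, and put $\langle f\rangle=\E\int_Qf$ and $|f|_r=\langle|f|^r\rangle^{1/r}$. In these norms, convolution with a measure is bounded by the mass of the measure. Summing over cells and using stationarity shows that $\langle U^*f\rangle=\langle f\rangle$ for every stationary Markov kernel $U$.

Let $\mathcal H$ be the space of stationary functions of $\eta_0$ with $|f|_4<\infty$. For $f\in\mathcal H$ write $f_k=f_{k,0}$. For small $\vt\in\mathbb C^d$ put $e_\vt(x)=e^{-\vt\cdot x}$ and
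\[
\PP_\vt f=\E\big(e_{-\vt}\,U^*_{0,1}(e_\vt f_1)\,\big|\,\F_0\big).
\]
By (K1) this is an analytic family of bounded operators on $\mathcal H$. By the Markov property, $\PP_\vt^n$ is given by the same formula with $U^*_{0,n}$ and $f_n$.

\begin{lemma}\label{l:gap}
If $f\in\mathcal H$ and $\langle f\rangle=0$, then $|\PP_0^nf|_4\le Ce^{-cn}|f|_4$.
\end{lemma}

\begin{proof}
For any $f\in\mathcal H$ let $P^nf=\E(f_n|\F_0)$. By {\bf H3} and interpolation with $L^\infty$,
\begin{equation}\label{L4}
|P^nf-\E f|_4\le Ce^{-cn}|f|_4 .
\end{equation}
By (K1), $|\PP_0^nf|\le K_n*P^n|f|$. The mass of $K_n$ is $O(n^d)$, and its absolutely continuous part maps the periodic function $\E|f|$ to a function bounded by $Cn^d|f|_1$. Hence $|\PP_0^nf|_4\le Ce^{-cn}|f|_4+Cn^d|f|_1$. We iterate this with one large $n$, using $|\PP_0f|_1\le|f|_1$, and obtain for all $n$
\[
|\PP_0^nf|_4\le C_1e^{-cn}|f|_4+C_1|f|_1 .
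\]
Now let $\langle f\rangle=0$, so that $q*\E f=0$. By (K2), $U_{0,n}$ is a convex combination, with weights $p^n$ and $1-p^n$, of $q^{*n}(y-x)dy$ and another Markov kernel. Therefore \eqref{L4} gives
\[
|\PP_0^nf|_1\le(1-p^n)|f|_1+C_2p^ne^{-cn}|f|_4 .
\]
Fix $n$ with $C_1(1+2C_2)e^{-cn}\le\frac12$. On functions with $\langle f\rangle=0$, the operator $\PP_0^n$ contracts the norm $|f|_4+2C_1p^{-n}|f|_1$ by the factor $1-p^n/2$.
\end{proof}

Thus $1$ is a simple eigenvalue of $\PP_0$, and the rest of the spectrum lies in a smaller disc. A simple isolated eigenvalue and its spectral projection depend analytically on parameters \cite[Ch.~VII]{Kato}. So for small $\vt$, in $\mathcal H$,
\begin{equation}\label{spec}
\PP_\vt^nf=e^{n\psi(\vt)}\,l^\vt(f)\,g^\vt+O(e^{-cn}|f|_4).
\end{equation}
Here $\psi$, $g^\vt$ and the functional $l^\vt$ are analytic in $\vt$ and real for real $\vt$, with $l^0=\langle\cdot\rangle$ and $\langle g^\vt\rangle=1$. We define $\beta$ and $\Theta$ by
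\begin{equation}\label{psi}
\psi(\vt)=-\beta\cdot\vt+\Theta\vt\cdot\vt+O(|\vt|^3).
\end{equation}
We shall shrink the neighbourhood of $\vt=0$ finitely many times, so that $|\vt|$ and $|\psi(\vt)|$ are small compared with the rates $c$.

For real $\vt$ the operator $\PP_\vt$ is positive, so $g^\vt\ge0$. By (K1),
\[
g^\vt\le e^{-c}Pg^\vt+Ce^{-c|\cdot|}*Pg^\vt .
\]
Iterating in the first term gives $g^\vt\le C\sum_{j\ge1}e^{-cj}e^{-c|\cdot|}*P^jg^\vt$, and hence
\begin{equation}\label{gsup}
\E\,\operatorname*{ess\,sup}_Q(g^\vt)^2\le C .
\end{equation}

For real $t\ge0$ consider the stationary function $w^\vt_t=e_{-\vt}U^*_{0,t}e_\vt$, which is bounded by $Ce^{Ct}$. Applying \eqref{spec} with $n=\lfloor t\rfloor$ and $f=\E(w^\vt_{t-n}|\F_0)$ gives
\begin{equation}\label{w}
\E(w_t^\vt|\F_0)=\lambda_t(\vt)g^\vt+O(e^{-ct}),\qquad \lambda_t(\vt)=e^{t\psi(\vt)}\big(1+O(|\vt|)\big),
\end{equation}
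with $\lambda_t$ analytic.

\subsection{Energy estimates}

For later use in Section \ref{s:tail} we carry the weight
\[
\varpi_t(x)=\exp\big(-\kappa\cdot x-t\psi(\kappa)\big),\qquad\kappa\in\R^d\ \text{small}.
\]
Theorem \ref{t:bulk} needs only $\kappa=0$, that is, $\varpi=1$. In estimates over a given time lag $n$ we take $|\kappa|$ small depending on $n$. The constants depend neither on $\kappa$ nor on $n$ unless this is indicated.

For an $\F_k$-measurable random function $f$ define
\begin{gather*}
\|f\|_k^2=\E\int|\varpi_kf|^2dx,\qquad
[f]_k^2=\sum_{z\in\Z^d}\Big\|\E\Big(\int_{Q_z}|\varpi_kf|^2dx\,\Big|\,\eta_k\Big)\Big\|_{L^2(\Omega)},\\
Df(x)=\Big(\int_{[-2,2]^d}|f(x+y)-f(x)|^2dy\Big)^{1/2}.
\end{gather*}
Note that $\|Df\|_{L^2}^2\asymp\int\min\{1,|\theta|^2\}|\hat f|^2d\theta$. The quantity $[f]_k^2$ is the supremum of $\sum_z\E(F_z\int_{Q_z}|\varpi_kf|^2)$ over functions $F_z\ge0$ of $\eta_k$ with $\E F_z^2\le1$. So $[\cdot]_k$ is a monotone norm, and $\|f\|_k\le[f]_k$ with equality for deterministic $f$. Translation by $y$ has norm at most $Ce^{|\kappa||y|}$.

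We use two further properties. First, let $n\ge0$, and let $F_z$ be functions of $(\eta_{k+n},\zeta_{k+n},\zeta_{k+n+1},\dots)$, each distributed as $F$. By the Markov property,
\begin{equation}\label{dec}
\Big|\sum_z\E\Big(F_z\int_{Q_z}|\varpi_kf|^2dx\Big)-\E F\,\|f\|_k^2\Big|\le\rho(n)\|F\|_{L^2(\Omega)}[f]_k^2 .
\end{equation}
For the same reason $[f]^2_{k+n}\le C(\|f\|_k^2+\rho(n)[f]_k^2)$.

Second, averaging over an intermediate point gives $|f(x+y)-f(x)|\le C(Df(x)+Df(x+y))$ for $|y|\le1$. Hence, for all $y$,
\begin{equation}\label{chain}
[f(\cdot+y)-f]_k\le C(1+|y|)e^{|\kappa||y|}[Df]_k,\qquad [Df]_k\le C[f]_k,
\end{equation}
and the same holds for $\|\cdot\|_k$.

By (K1),
\[
|U_{k,k+n}f|\le\int|f(\cdot+y)|K_n(dy),\qquad |U_{k,k+n}f-f|\le S_nf:=\int|f(\cdot+y)-f|K_n(dy).
\]
Both majorants are $\F_k$-measurable, and $\int(1+|y|)e^{|\kappa||y|}K_n(dy)\le Cn^{d+1}$. Therefore
\begin{equation}\label{RH0}
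\begin{aligned}
[U_{k,k+n}f]_{k+n}^2&\le Cn^{2d+2}\big(\|f\|_k^2+\rho(n)[f]_k^2\big),\\
[DU_{k,k+n}f]_{k+n}^2&\le Cn^{2d+2}\big(\|Df\|_k^2+\rho(n)[Df]_k^2\big).
\end{aligned}
\end{equation}
Fix a lag for which $Cn^{2d+2}\rho(n)\le\frac12$ and sum over $k$. Let $[f]_0<\infty$ and $f^k=U_{0,k}f$. For all $m\ge1$ and $\alpha\in[0,1]$ we obtain
\begin{equation}\label{RH}
\sum_{k<m}e^{-\alpha k}[f^k]_k^2\le C_3[f]_0^2+C_3\sum_{k<m}e^{-\alpha k}\|f^k\|_k^2 ,
\end{equation}
and likewise with $Df^k$ and $Df$ in place of $f^k$ and $f$.

Put $\tilde g=g^{2\kappa}$ and $\varrho=e^{\psi(2\kappa)-2\psi(\kappa)}=1+O(|\kappa|^2)$. The energy and the dissipation are
\[
\NN_k(f)=\E\int\tilde g_k|\varpi_kf|^2dx,\qquad
\DD_{k,n}(f)=\E\int\tilde g_{k+n}(x)\,\varpi_{k+n}^2(x)\Var_{U_{k,k+n}(x,\cdot)}(f)\,dx .
\]
By \eqref{gsup}, $\NN_k(f)\le C[f]_k^2$. Since $\tilde g$ is an eigenfunction of $\PP_{2\kappa}$,
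\begin{equation}\label{bal}
\DD_{k,n}(f)=\varrho^n\NN_k(f)-\NN_{k+n}(U_{k,k+n}f).
\end{equation}

\begin{lemma}\label{l:energy}
There is an integer $\ell$ such that, uniformly in $m\ge1$, $\alpha\in[0,1]$ and small $\kappa$,
\[
\sum_{k<m}e^{-\alpha k}[Df^k]_k^2\le C[Df]_0^2+C\sum_{k<m+\ell}e^{-\alpha k}\DD_{k,1}(f^k).
\]
\end{lemma}

\begin{proof}
Let $\ell\ge2$ and $x\in Q_{z-\ell z_0}$. By (K2), the measure $U_{k,k+\ell}(x,\cdot)$ dominates a multiple of Lebesgue measure on $Q_z+[-2,2]^d$. So the variance of $f^k$ under it is at least $c_\ell\int_{Q_z}(Df^k)^2$. Apply \eqref{dec} to $F_z=\int_{Q_{z-\ell z_0}}\tilde g_{k+\ell}$, which has mean one:
\[
\DD_{k,\ell}(f^k)\ge c_\ell\big(\|Df^k\|_k^2-C_4\rho(\ell)[Df^k]_k^2\big).
\]
The constant $C_4$ does not depend on $\ell$. Choose $\ell$ with $C_3C_4\rho(\ell)\le\frac12$, insert this bound into \eqref{RH} for $Df^k$, and absorb the last term. Finally, \eqref{bal} gives $\DD_{k,\ell}(f^k)=\sum_{j<\ell}\varrho^{\ell-1-j}\DD_{k+j,1}(f^{k+j})$.
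\end{proof}

From now on $u$ is a solution with deterministic initial data. We put
\[
Z=\varpi u,\qquad b_k=[Du_k]_k^2,
\]
and assume $Z_0\in L^1\cap L^2$. Lemma \ref{l:energy}, \eqref{bal} and \eqref{RH0} give
\begin{equation}\label{energy}
\sum_{k<m}e^{-\alpha k}b_k\le C\|Z_0\|_{L^2}^2+C|\kappa|^2\sum_{k<m}e^{-\alpha k}[u_k]_k^2 .
\end{equation}
By (K1) and \eqref{chain}, for any fixed $\theta_0>0$ and $k=\lfloor t\rfloor$,
\begin{equation}\label{high}
\E\|Z(\cdot,t)-Z_k\|_{L^2}^2+\E\int_{|\theta|>\theta_0}|\hat Z(\theta,t)|^2d\theta\le C\big(b_k+|\kappa|^2[u_k]_k^2\big).
\end{equation}

We can now check that $\Theta$ is positive definite. Let $\kappa=0$, and let $\hat u_0$ be smooth and supported in a small ball around the origin. On that ball $\E\hat u_n(\theta)=\langle\PP^n_{i\theta}1\rangle\hat u_0(\theta)$. As $\hat u_0$ is arbitrary, \eqref{energy} and Jensen's inequality give $\sum_n|\langle\PP_{i\theta}^n1\rangle|^2\le C|\theta|^{-2}$ almost everywhere on the ball. By \eqref{spec} this forces $\operatorname{Re}\psi(i\theta)\le-c|\theta|^2$, as required.

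Put $\beta_\kappa=-\nabla\psi(\kappa)$ and $G_t(\theta)=\exp(-it\beta_\kappa\cdot\theta-t\Theta\theta\cdot\theta)$. Fix a small $\theta_0$. For $|\theta|\le\theta_0$ and $\vt=\kappa+i\theta$, Taylor's formula for $\psi$ at $\kappa$ gives
\begin{equation}\label{G}
\big|e^{-t\psi(\kappa)}\lambda_t(\vt)-G_t(\theta)\big|\le C|\vt|e^{-c|\theta|^2t}.
\end{equation}

\subsection{Equation for the fluctuations}

Order $\Z^d$ lexicographically and put
\[
\Pi_{k,z}=\E(\cdot\,|\F_k,\ \zeta_{k,z'},z'\preceq z)-\E(\cdot\,|\F_k,\ \zeta_{k,z'},z'\prec z).
\]
These are mutually orthogonal projections. By the Hoeffding decomposition and {\bf H3}, every square integrable function $X$ of $(\eta_0,\zeta_0,\zeta_1,\dots)$ satisfies $X-\E X=\sum_{k,z}\Pi_{k,z}X$. Also, $\Pi_{k,z}X$ is a conditional expectation of $X-X'$, where $X'$ is obtained by resampling $\zeta_{k,z}$.

For a small $\nu>0$ and random functions $\gamma,f$ set
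\[
F(\gamma)=\int e^{\nu|x|}|\gamma|^2dx,\qquad \tn\gamma^2=\|F(\gamma)\|_{L^2(\Omega)},\qquad
(\gamma,f)_z=\int\gamma(x)\Big(f(x)-\int_{Q_z}f\Big)dx .
\]
The Cauchy--Schwarz inequality gives
\[
|(\gamma_{k,z},f)_z|^2\le CF(\gamma)_{k,z}\int e^{-\nu|y|}\int_{Q_z}|f(x+y)-f(x)|^2dx\,dy .
\]
If $\gamma$ is a function of $(\eta_0,\zeta_0)$ and $f$ is $\F_k$-measurable, then \eqref{dec} and \eqref{chain} yield
\begin{equation}\label{pair}
\sum_z\varpi_k(z)^2\,\E|(\gamma_{k,z},f)_z|^2\le C\tn\gamma^2[Df]_k^2 .
\end{equation}
For deterministic $f$ this holds for any $\gamma$.

\begin{lemma}\label{l:sens}
Let $\vt\in\mathbb C^d$ be small, $t\ge0$ real and $j\ge0$ an integer. The function $\Gamma^\vt_{t,j}=\Pi_{-j,0}U^*_{0,t}e_\vt$ has zero integral, and
\[
\Gamma^\vt_{t,j}=\lambda_t(\vt)\gamma^{\vt,j}+r^\vt_{t,j},\qquad \tn{\gamma^{\vt,j}}\le Ce^{-cj},\qquad\tn{r^\vt_{t,j}}\le Ce^{-c(t+j)} .
\]
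Both $\gamma^{\vt,j}$ and $r^\vt_{t,j}$ are analytic in $\vt$, and for $j=0$ they are functions of $(\eta_0,\zeta_0)$.
\end{lemma}

\begin{proof}
Let $U'$ correspond to resampling $\zeta_{-j,0}$. Then $\int(U-U')^*e_\vt\,dy=\int e_\vt\,(U1-U'1)\,dx=0$, and the integrals converge absolutely by (K3). This proves the first claim.

Put $\mathfrak g=e^{-\psi(\vt)}e_{-\vt}U_{0,1}^*(e_\vt g^\vt_1)$. By \eqref{w}, $|\E(w_t^\vt|\F_1)-\lambda_t\mathfrak g|_4\le Ce^{-ct}$; for $t<1$ this is trivial. Let $X_t=\Pi_{-j,0}w_t^\vt$ and $X=\Pi_{-j,0}\mathfrak g$, and let $n_z$ denote the norm of $L^4(Q_z\times\Omega)$. By \eqref{L4},
\begin{equation}\label{sa}
n_z(X)\le Ce^{-cj},\qquad n_z(X_t-\lambda_tX)\le Ce^{-c(t+j)} .
\end{equation}
By (K3), $\E\int_{Q_z}|X_t|\le Ce^{C(t+j)-c|z|}$. Since $|X_t|\le Ce^{Ct}$, it follows that
\begin{equation}\label{sb}
n_z(X_t)\le Ce^{C(t+j)-c|z|}.
\end{equation}
Fix a small $\sigma>0$. If $j\le\sigma|z|$, comparing \eqref{sa} and \eqref{sb} at $t=\sigma|z|$ gives $n_z(X)\le Ce^{-c|z|}$. Together with \eqref{sa} this shows that $n_z(X)\le Ce^{-c(j+|z|)}$ in all cases.

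For $X_t-\lambda_tX$ we use \eqref{sa} if $t+j\ge\sigma|z|$. Otherwise we use \eqref{sb} and the bound on $X$. After decreasing $\sigma$ we get $n_z(X_t-\lambda_tX)\le Ce^{-c(t+j+|z|)}$. Now take $\gamma^{\vt,j}=e_\vt X$ and sum over $z$. The series converge uniformly in $\vt$, which gives analyticity.
\end{proof}

\begin{prop}\label{p:rep}
Let $\gamma=\gamma^{0,0}$ and $\Delta_{k,z}=\varpi_k(z)(\gamma_{k,z},u_k)_z$. The $\Delta_{k,z}$ are orthogonal, and $\sum_z\E\Delta_{k,z}^2\le Cb_k$. For $|\theta|\le\theta_0$ and $\vt=\kappa+i\theta$,
\begin{gather}
\hat Z(\theta,t)-\E\hat Z(\theta,t)=\sum_{0\le k\le t}\sum_zG_{t-k}(\theta)e^{-i\theta\cdot z}\Delta_{k,z}+\mathcal R(\theta,t),\label{rep}\\
\E|\mathcal R|^2\le C\sum_{0\le k\le t}\big(|\vt|^2e^{-c|\theta|^2(t-k)}+e^{-c(t-k)}\big)b_k+Ce^{-c|\theta|^2t}b_0 .\label{rem}
\end{gather}
In particular,
\begin{equation}\label{var}
\Var\hat Z(\theta,t)\le C\sum_{0\le k\le t}e^{-c|\theta|^2(t-k)}b_k .
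\end{equation}
Furthermore,
\begin{equation}\label{mean}
|\E\hat Z(\theta,t)-G_t(\theta)\hat Z_0(\theta)|\le Ce^{-c|\theta|^2t}\Big(|\vt||\hat Z_0(\theta)|+\Big(\sum_{z\ne0}|\hat Z_0(\theta+2\pi z)|^2\Big)^{1/2}\Big).
\end{equation}
\end{prop}

\begin{proof}
The first claims follow from $\Pi_{k,z}\Delta_{k,z}=\Delta_{k,z}$ and \eqref{pair}. For $0\le k\le t$ we have $\hat Z(\theta,t)=e^{-t\psi(\kappa)}\int(U^*_{k,t}e_\vt)u_k\,dx$, and $u_k$ is $\F_k$-measurable. Since $\Gamma^\vt_{t-k,0}$ has zero integral,
\[
\Pi_{k,z}\hat Z(\theta,t)=e^{-(t-k)\psi(\kappa)}e^{-i\theta\cdot z}\,\varpi_k(z)\big((\Gamma^\vt_{t-k,0})_{k,z},u_k\big)_z .
\]
By Lemma \ref{l:sens}, Cauchy's estimate in $\vt$ and \eqref{G},
\[
\tn{e^{-t\psi(\kappa)}\Gamma^\vt_{t,0}-G_t(\theta)\gamma}\le C|\vt|e^{-c|\theta|^2t}+Ce^{-ct}.
\]
With \eqref{pair} this accounts for the sum in \eqref{rem}. In the same way $\Pi_{-j,z}\hat Z$ is expressed through $((\Gamma^\vt_{t,j})_{0,z},u_0)_z$. So the negative times contribute at most $C\sum_je^{-cj}e^{-c|\theta|^2t}b_0$.

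For the mean, write $\E\hat Z(\theta,t)=\int e^{-i\theta\cdot x}\,e^{-t\psi(\kappa)}\E w_t^\vt(x)\,Z_0(x)dx$. By \eqref{w}, the periodic function $e^{-t\psi(\kappa)}\E w^\vt_t$ has norm at most $Ce^{-c|\theta|^2t}$ in $L^2(Q)$. The analytic function $\langle w^\vt_t\rangle-\lambda_t(\vt)$ is $O(e^{-ct})$ and vanishes at $\vt=0$, so it is $O(|\vt|e^{-ct})$. Expanding the periodic function in a Fourier series and using \eqref{G} gives \eqref{mean}.
\end{proof}

\subsection{Two-scale approximation of the noise}

It remains to approximate $\Delta_{k,z}$. The key step is that the increments of a solution become small if its coarse-grained gradient is small. Fix a smooth compactly supported probability density $\phi$. For an integer $R\ge1$ put $\phi_R=R^{-d}\phi(\cdot/R)$ and $M=R^{2d+3}$.

\begin{lemma}\label{l:relax}
Let $f$ be $\F_k$-measurable with $[f]_k<\infty$, and let $|\kappa|$ be small depending on $R$. Then
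\[
\frac1M\sum_{j<M}[DU_{k,k+j}f]_{k+j}^2\le\frac CR[Df]_k^2+C\|\nabla\phi_R*f\|_k^2 .
\]
\end{lemma}

\begin{proof}
Take $k=0$, $n=M+\ell$ and $h=\phi*\phi_R*f$. By Lemma \ref{l:energy} and \eqref{bal}, the sum on the left is at most
\[
C[Df]_0^2+C\DD_{0,R}(f)+C\DD_{R,n}(U_{0,R}f).
\]
Bound the variance by the mean square deviation from $f(x)$. Then (K1), \eqref{gsup}, \eqref{dec} and \eqref{chain} give $\DD_{0,R}(f)\le CR^{d+2}[Df]_0^2$. The quadratic form $\DD_{R,n}$ is non-negative and bounded by $C\NN_R$, and $|U_{0,R}f-h|\le S_Rf+|f-h|$. Hence
\[
\DD_{R,n}(U_{0,R}f)\le CR^{2d+2}[Df]_0^2+2\DD_{R,n}(h).
\]

In $\DD_{R,n}(h)$ we bound the variance by the mean square deviation from $h(x-\beta n)$. For $y\in\Z^d$ let $L=L(y)=\lceil1+|y+\beta n|\rceil$. Let $y_0,\dots,y_L$ be lattice points nearest to equally spaced points of the segment $[-\beta n,y]$. For $x\in Q_z$ and $x'\in Q_{z+y}$,
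\[
|h(x')-h(x-\beta n)|^2\le CL\sum_{i=0}^L\int_{Q_{z+y_i}}(h^*)^2,\qquad h^*=\mathbf 1_B*|\nabla\phi_R*f|,
\]
where $B$ is a fixed large ball. We have $\|h^*\|_0\le C\|\nabla\phi_R*f\|_0$ and, by \eqref{chain}, $[h^*]_0\le C[Df]_0$. Apply \eqref{dec} with lag $R$ to the translates of $F^y=\int_Q\tilde g_{R+n}(x)U_{R,R+n}(x,Q_y)dx$:
\[
\DD_{R,n}(h)\le C\sum_yL(y)^2e^{C|\kappa|(|y|+n)}\Big(\E F^y\,\|h^*\|_0^2+\rho(R)\|F^y\|_{L^2(\Omega)}[h^*]_0^2\Big).
\]
By (K1), the total coefficient of $[h^*]_0^2$ is at most $Cn^{d+2}\rho(R)\le C$.

We claim that the total coefficient of $\|h^*\|_0^2$ is at most $Cn$. By dominated convergence it suffices to check this for $\kappa=0$. Stationarity gives
\[
\E\int_Qg^0_n(x)\int e^{\vt\cdot(x'-x+\beta n)}U_{0,n}(x,dx')\,dx=e^{n\beta\cdot\vt}\langle\PP_\vt^ng^0\rangle .
\]
By \eqref{spec} and \eqref{psi}, the Laplacian of the right-hand side at $\vt=0$ is $O(n)$, which is the claim. Dividing by $M$ completes the proof.
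\end{proof}

For $R|\kappa|\le1$, Plancherel's theorem gives
\begin{equation}\label{plan}
\|\nabla\phi_R*f\|_k^2\le C|\kappa|^2\|f\|_k^2+C\int\frac{|\theta|^2}{(1+R|\theta|)^{2d+4}}\,\E|\widehat{\varpi_kf}(\theta)|^2d\theta .
\end{equation}

In the rest of this subsection $\gamma$ is any function of $(\eta_0,\zeta_0)$ with $\tn\gamma<\infty$. Let $\mathbf x$ denote the identity map of $\R^d$, and define the random vector
\[
\Xi^R=\Xi^R(\gamma)=\frac1M\sum_{j<M}(\gamma,U_{-j,0}\mathbf x)_0 .
\]
By (K1), $|\Xi^R|^2\le C_RF(\gamma)$.

\begin{prop}\label{p:two}
Let $\bar u$ be a smooth random function such that $\bar u(\cdot,t)$ is $\F_{\lfloor t\rfloor}$-measurable, and let $v=u-\bar u$. Let $H_k$ be equal on $Q_z$ to the supremum of $|\nabla^2\bar u|+|\partial_t\nabla\bar u|$ over $Q_z\times[k-M,k]$. If $[\bar u_k]_k<\infty$ for all $k$ and $|\kappa|$ is small depending on $R$, then
\begin{multline*}
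\sum_{M\le k\le N}\sum_z\varpi_k(z)^2\,\E\big|(\gamma_{k,z},u_k)_z-\nabla\bar u(z,k)\cdot\Xi^R_{k,z}\big|^2\\
\le C\tn\gamma^2\Big(\sum_{0\le k\le N}\big(R^{-1}[Dv_k]_k^2+\|\nabla\phi_R*v_k\|_k^2\big)+C_R\sum_{M\le k\le N}[H_k]_k^2\Big).
\end{multline*}
\end{prop}

\begin{proof}
Put $\tilde u_k=M^{-1}\sum_{j<M}U_{k-j,k}\bar u_{k-j}$, so that $u_k-\tilde u_k=M^{-1}\sum_{j<M}U_{k-j,k}v_{k-j}$. By \eqref{pair}, convexity and Lemma \ref{l:relax}, replacing $u_k$ with $\tilde u_k$ costs the first sum on the right.

Let $H^*_{k,z}=\sum_{z'}e^{-\nu|z'-z|/8}H_k(z')$. For $j<M$, Taylor's formula gives
\[
|\bar u(x,k-j)-\bar u(z,k-j)-\nabla\bar u(z,k)\cdot(x-z)|\le C_Re^{\nu|x-z|/4}H^*_{k,z}.
\]
By (K1), this bound persists after applying $U_{k-j,k}$. The pairing ignores constants, so
\[
|(\gamma_{k,z},\tilde u_k)_z-\nabla\bar u(z,k)\cdot\Xi^R_{k,z}|^2\le C_RF(\gamma)_{k,z}(H^*_{k,z})^2 .
\]
Summing with the help of \eqref{dec} gives the last term.
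\end{proof}

Set $t_k=\eps^2k$ and $x_{k,z}=\eps(z-\beta_\kappa k)$, where the small vector $\kappa$ may depend on $\eps$.

\begin{lemma}\label{l:clt}
Let $X$ be a square integrable random vector with $\Pi_{0,0}X=X$. Let $\varphi$ be a vector-valued, locally Riemann integrable function on $\R^d\times[0,T]$ with $|\varphi|\le C(1+|x|)^{-d-1}$. Then
\[
\eps^{d/2+1}\sum_{0\le k\le N}\sum_z\varphi(x_{k,z},t_k)\cdot X_{k,z}
\]
converges in law to a centred Gaussian variable with variance $\iint\E(\varphi\cdot X)^2dx\,dt$.
\end{lemma}

\begin{proof}
By orthogonality we may assume that $\varphi$ has compact support. In lexicographic order the terms form a martingale difference array. By McLeish's theorem \cite[Theorem 2.3]{McL74}, it suffices that the largest term tend to zero in $L^2$ and that the sum of squares converge in probability to the stated variance.

The first condition holds because the $X_{k,z}$ are identically distributed and square integrable. The time shift is ergodic by {\bf H3}. So $X\otimes X-\E(X\otimes X)$ can be approximated in $L^1$ by coboundaries $Y_{1,0}-Y$. The weights $\eps^{d+2}\varphi\otimes\varphi(x_{k,z},t_k)$ are bounded in $\ell^1$ and change by $o(1)$ in $\ell^1$ when $k$ is shifted by one. Summation by parts gives the second condition.
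\end{proof}

\subsection{Proof of Theorem \ref{t:bulk}}

Take $\kappa=0$, $u_0=\imath(\eps\,\cdot)$, $\bar u(x,t)=u^0(\eps(x-\beta t),\eps^2t)$ and $v=u-\bar u$. By \eqref{energy} and \eqref{RH0},
\begin{equation}\label{bb}
\sum_{k\le N}\big(b_k+[D\bar u_k]_k^2\big)\le C\eps^{-d},\qquad b_k\le C_R\eps^{2-d}\quad\text{for }k\le M .
\end{equation}
Since $\imath$ is a Schwartz function, \eqref{mean} gives
\[
\int_{|\theta|\le\theta_0}(1+\eps^{-2}|\theta|^2)\,|\E\hat v(\theta,t)|^2d\theta\le C\eps^{2-d}.
\]
Together with \eqref{high} and \eqref{bb}, this proves \eqref{meanrate}.

By \eqref{var}, $|\theta|^2\sum_{k\le N}\Var\hat u_k(\theta)\le C\eps^{-d}$ for $|\theta|\le\theta_0$. Inserting these bounds into \eqref{plan}, and using \eqref{bb} for $|\theta|>\theta_0$, we get
\[
\sum_{k\le N}\|\nabla\phi_R*v_k\|_k^2\le C\eps^{-d}(R^{-1}+\eps^2).
\]
Also $[H_k]_k^2\le C_R\eps^{4-d}$. Thus Proposition \ref{p:two} gives, for any $\gamma$ as there,
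\begin{equation}\label{appbulk}
\limsup_{\eps\to0}\eps^d\sum_{0\le k\le N}\sum_z\E\big|(\gamma_{k,z},u_k)_z-\eps\nabla u^0(x_{k,z},t_k)\cdot\Xi^R_{k,z}\big|^2\le CR^{-1}\tn\gamma^2 .
\end{equation}
Comparing two values $R\le R'$, we find $\iint\E|\nabla u^0\cdot(\Xi^R-\Xi^{R'})|^2\le CR^{-1}\tn\gamma^2$. The vectors $\Xi^R$ do not depend on $\imath$, and for a Gaussian $\imath$ the matrix $\iint\nabla u^0\otimes\nabla u^0$ is positive definite. So $\Xi^R(\gamma)$ converges in $L^2(\Omega)$ to a limit $\Xi(\gamma)$, and
\begin{equation}\label{XiR}
\|\Xi(\gamma)-\Xi^R(\gamma)\|_{L^2(\Omega)}\le CR^{-1/2}\tn\gamma .
\end{equation}
We now take $\gamma=\gamma^{0,0}$ and define
\begin{equation}\label{Xi}
\Xi=\Xi(\gamma^{0,0}),\qquad A=\big(\E\,\Xi\otimes\Xi\big)^{1/2}.
\end{equation}
Then $\Pi_{0,0}\Xi=\Xi$, and the left-hand side of \eqref{appbulk} vanishes if $\Xi^R$ is replaced with $\Xi$.

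We have $\hat V^\eps(\xi,t)=\eps^{d/2}e^{i\beta\cdot\xi t/\eps}(\hat u-\E\hat u)(\eps\xi,t/\eps^2)$. By \eqref{rep}, \eqref{rem} and \eqref{bb},
\begin{equation}\label{lin}
\hat V^\eps(\xi,t)=\eps^{d/2+1}\sum_{0\le t_k\le t}\sum_ze^{-(t-t_k)\Theta\xi\cdot\xi-i\xi\cdot x_{k,z}}\,\nabla u^0(x_{k,z},t_k)\cdot\Xi_{k,z}+o(1)
\end{equation}
in $L^2(\Omega\times(0,T))$, locally uniformly in $\xi$. Let $\varphi$ be a real function with $\hat\varphi\in C_c^\infty(\R^d\times(0,T))$, and put
\begin{equation}\label{Gphi}
\mathcal G_\varphi(\cdot,r)=\int_r^Te^{(t-r)\dv(\Theta\nabla)}\varphi(\cdot,t)\,dt .
\end{equation}
By \eqref{lin} and Lemma \ref{l:clt} applied to $\mathcal G_\varphi\nabla u^0$, the variable $\iint V^\eps\varphi$ converges in law to $\iint\mathcal G_\varphi\nabla u^0\cdot A\,dW=\iint V\varphi$. By linearity this holds jointly for finitely many $\varphi$.

It also follows from \eqref{lin} that $\int_0^T\E|\hat V^\eps(\xi,t)|^2dt\to\int_0^T\E|\hat V(\xi,t)|^2dt$ for each $\xi$. By \eqref{var} and \eqref{bb}, the left-hand side is at most $C(1+|\xi|^2)^{-1}$ for $|\xi|\le\theta_0/\eps$. By \eqref{high}, the higher frequencies contribute at most $C\eps^{2-d+2s}$ to the expected squared norm in $\mathcal X=L^2(0,T;H^{-s})$. Since $s>\frac d2-1$, we conclude that $\E\|V^\eps\|_{\mathcal X}^2\to\E\|V\|_{\mathcal X}^2$.

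Choose an orthonormal basis of $\mathcal X$ whose coordinates are functionals of the above form, and let $\pi_n$ be the projection on its first $n$ elements. Fatou's lemma for $\pi_nV^\eps$ gives
\[
\limsup_{\eps\to0}\E\|V^\eps-\pi_nV^\eps\|_{\mathcal X}^2\le\E\|V-\pi_nV\|_{\mathcal X}^2 .
\]
The right-hand side tends to zero as $n\to\infty$, so $V^\eps$ converges in law in $\mathcal X$. \qed

\section{The tail case}\label{s:tail}

From now on $d=1$. We follow the weighted solution along the ray of velocity $\beta_\kappa$:
\[
Z^\eps(x,t)=Z\Big(\frac x\eps+\frac{\beta_\kappa t}{\eps^2},\frac t{\eps^2}\Big),\qquad Z(x,t)=e^{-\kappa x-t\psi(\kappa)}u(x,t).
\]
The initial data are deterministic, may depend on $\eps$, and satisfy the following condition.
\begin{itemize}
\item[{\bf H5}] The functions $Z^\eps(\cdot,0)$ are bounded in $L^1(\R)$ and have total variation $o(1/\eps)$. Their Fourier transforms converge pointwise to that of a finite measure $\mathfrak m$.
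\end{itemize}

\begin{theorem}\label{t:tail}
Assume {\bf H1}--{\bf H5} and let $\kappa=\eps^{1/2}$. Then $Z^\eps$ converges in law in $L^2_{\rm loc}(\R\times[0,T])$ to the mild It\^o solution of
\begin{equation}\label{SHE}
d\ZZ=\Theta\,\partial_x^2\ZZ\,dt+A\ZZ\,dW,\qquad\ZZ(\cdot,0)=\mathfrak m,
\end{equation}
where $\Theta$ and $A$ are the constants of Theorem \ref{t:bulk}.
\end{theorem}

\begin{remark}
The step $u_0=(\kappa/\eps)\mathbf 1_{[0,\infty)}$ satisfies {\bf H5} with $\mathfrak m=\delta_0$. In this case $(\eps/\kappa)u(x,t)$ is the probability, for a given medium, that a particle started at $(x,t)$ and run backwards in time ends in $[0,\infty)$. Since $\beta_\kappa=\beta-2\Theta\kappa+O(\kappa^2)$, the theorem describes this probability at distance of order $t^{3/4}$ from the front $x=\beta t$. The solution $\ZZ$ is almost surely positive for $t>0$ \cite{MF14}. Hence $\log Z^\eps$ converges in law, for the topology of local convergence in measure, to $\log\ZZ$. This is the Hopf--Cole solution of the KPZ equation with narrow wedge initial data.
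\end{remark}

\subsection{A priori estimates}

Condition {\bf H5} gives $b_0+\|Z_0\|_{L^2}^2=o(\eps^{-2})$ and $|\hat Z_0(\theta)|\le\min\{C,o(1)/|\theta|\}/\eps$. By \eqref{mean}, for $|\xi|\le\theta_0/\eps$,
\begin{equation}\label{meantail}
\E\hat Z^\eps(\xi,t)=e^{-\Theta\xi^2t}\hat Z^\eps(\xi,0)+O\big((|\kappa|+\eps|\xi|+o(1))e^{-c\xi^2t}\big).
\end{equation}

\begin{lemma}\label{l:apr}
We have $\sum_{k\le N}[u_k]_k^2\le C\eps^{-3}$ and $\sum_{k\le N}b_k\le C\kappa^2\eps^{-3}$.
\end{lemma}

\begin{proof}
Let $\alpha=\alpha_1\eps^2$, $S=\sum_{k\le N}e^{-\alpha k}b_k$ and $S'=\sum_{k\le N}e^{-\alpha k}[u_k]_k^2$. By \eqref{energy}, $S\le C\eps^{-2}+C\kappa^2S'$. Next we use \eqref{RH} and Plancherel's theorem. Low frequencies are bounded by \eqref{var} and \eqref{meantail}, and high ones by \eqref{high}:
\begin{equation}\label{Sprime}
S'\le C\eps^{-2}+C\int_{|\theta|\le\theta_0}\frac{\eps^{-2}+S}{\alpha+\theta^2}\,d\theta+CS+C\kappa^2S' .
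\end{equation}
The integral is at most $C\alpha^{-1/2}(\eps^{-2}+S)$, and $\kappa^2\alpha^{-1/2}=\alpha_1^{-1/2}$. For a large fixed $\alpha_1$ the terms containing $S'$ are absorbed. This gives $S'\le C\eps^{-3}$, and then the bound on $S$.
\end{proof}

Since $T$ is arbitrary, these bounds also hold on a longer time interval. By \eqref{rep}, \eqref{rem} and \eqref{meantail},
\begin{equation}\label{mild}
\hat Z^\eps(\xi,t)=e^{-\Theta\xi^2t}\hat Z^\eps(\xi,0)+\eps\sum_{0\le t_k\le t}\sum_ze^{-\Theta\xi^2(t-t_k)-i\xi x_{k,z}}\Delta_{k,z}+o(1)
\end{equation}
in $L^2(\Omega\times(0,T))$, locally uniformly in $\xi$. Moreover $\eps^2\sum_{k\le N}\sum_z\E\Delta_{k,z}^2\le C$.

Let $\chi$ be a smooth probability density supported in $(-1,1)\times(1,2)$, and $\chi_\delta=\delta^{-2}\chi(\cdot/\delta)$. Extend $Z^\eps$ by zero to $t<0$ and put $Y^\eps=\chi_\delta*Z^\eps$. Thus $Y^\eps(\cdot,t)$ depends only on $Z^\eps$ before time $t-\delta$.

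\begin{lemma}\label{l:comp}
The quantity $\omega(\delta)=\limsup_{\eps\to0}\E\|Z^\eps-Y^\eps\|^2_{L^2(\R\times(0,T+1))}$ tends to zero as $\delta\to0$.
\end{lemma}

\begin{proof}
It suffices to estimate the effect of translating $Z^\eps$ by at most $2\delta$ in space and in time. By \eqref{high} and Lemma \ref{l:apr}, the frequencies $|\xi|>\theta_0/\eps$ contribute at most $C\kappa^2$. For the others, \eqref{var} and \eqref{meantail} give $\int\E|\hat Z^\eps(\xi,t)|^2dt\le C(1+\xi^2)^{-1}$. So the frequencies $|\xi|>K$ contribute at most $C/K+o(1)$.

For $|\xi|\le K$ we use \eqref{mild} and orthogonality. Translating the kernel $\mathbf 1_{t\ge0}e^{-\Theta\xi^2t}$ by at most $2\delta$ changes it by at most $C_K\delta$ in squared $L^2$ norm on a bounded interval. A spatial translation multiplies $\hat Z^\eps$ by $1+O(K\delta)$. Hence $\omega(\delta)\le C/K+C_K\delta$.
\end{proof}

\subsection{Approximation of the noise}

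Let $Y(x,t)=Y^\eps(\eps(x-\beta_\kappa t),\eps^2t)$. Define $Y^*$ in the same way from the convolution of $|Z^\eps|$ with the indicator of $[-2\delta,2\delta]\times[\delta/2,3\delta]$. For $j\le2$, the $j$-th derivatives of $Y$ are bounded by $C_\delta\eps^jY^*(x,t)$ at all points within macroscopic distance $\delta/2$ of $(x,t)$.

The norm $f\mapsto[f/\varpi_k]_k$ does not involve $\kappa$. Translations are uniformly bounded in it, and by the conditional Jensen inequality it does not increase with $k$. So (K1), Minkowski's inequality and Lemma \ref{l:apr} give
\begin{equation}\label{Y}
\sum_{k\le N}[Y_k/\varpi_k]_k^2\le C\eps^{-3},\qquad\sum_{k\le N}[Y^*_k/\varpi_k]_k^2\le C_\delta\eps^{-3}.
\end{equation}

\begin{lemma}\label{l:noise}
For all $R$ and small $\delta$,
\[
\limsup_{\eps\to0}\frac{\eps^3}{\kappa^2}\sum_{0\le k\le N}\sum_z\E\big|\Delta_{k,z}-\kappa Y^\eps(x_{k,z},t_k)\,\Xi^R_{k,z}\big|^2\le C\big(R^{-1}+\omega(\delta)\big).
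\]
\end{lemma}

\begin{proof}
We apply Proposition \ref{p:two} with $\bar u=Y/\varpi$. Then $\varpi\,\partial_x\bar u=\kappa Y+\partial_xY$, and $\varpi_kH_k\le C_\delta\kappa^2Y_k^*$ for small $\eps$. By \eqref{Y} and Lemma \ref{l:apr}, for small $\eps$,
\[
\sum_k[H_k]_k^2\le C_\delta\kappa^4\eps^{-3},\qquad\sum_k[Dv_k]_k^2\le C\kappa^2\eps^{-3}.
\]

Next we apply \eqref{plan} to $v_k$, noting that $\varpi v=Z-Y$. By \eqref{high} and the bounds on the derivatives of $Y$, sums over integer times can be compared with time integrals. This gives $\sum_k\|v_k\|_k^2\le\eps^{-3}(2\omega(\delta)+o(1))$.

In the integral term of \eqref{plan}, the function $Y$ contributes at most $C_\delta\eps^{-1}$ in total. For $Z$, the bounds \eqref{var} and \eqref{meantail} give $\theta^2\sum_k\E|\hat Z_k(\theta)|^2\le C\kappa^2\eps^{-3}$ when $|\theta|\le\theta_0$. Using \eqref{high} for the remaining $\theta$, we find that $Z$ contributes at most $CR^{-1}\kappa^2\eps^{-3}$.

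The term $\partial_xY\,\Xi^R$ contributes at most $C_{R,\delta}\,\eps^{-1}$, by \eqref{dec}, \eqref{Y} and $|\Xi^R|^2\le C_RF(\gamma)$. Finally, for $k<M$ we have $Y_k=0$ and $b_k\le C_Rb_0=o(\eps^{-2})$.
\end{proof}

\subsection{Proof of Theorem \ref{t:tail}}

For fixed $\delta$ the functions $Y^\eps$ are tight in $L^2_{\rm loc}$, because their derivatives are bounded in mean square. By Lemma \ref{l:comp}, every sequence $\eps\to0$ has a subsequence along which $Z^\eps$ converges in law. Put
\[
\mathcal W^{\eps,R}(f)=\eps^{3/2}\sum_{0\le k\le N}\sum_zf(x_{k,z},t_k)\,\Xi^R_{k,z}.
\]
Passing to a further subsequence, we may assume that $Z^\eps$ converges jointly with all $\mathcal W^{\eps,R}(\mathbf 1_B)$, where $R\ge1$ and $B$ is a rectangle with rational vertices. Denote the limit by $(\ZZ,(\mathcal W^R)_R)$. By Fatou's lemma, $\E\int_0^T\int\ZZ^2<\infty$.

By Lemma \ref{l:clt}, the $\mathcal W^R$ are jointly Gaussian white noises with covariances $\E\,\Xi^R\Xi^{R'}$. By \eqref{XiR}, they converge as $R\to\infty$ to a white noise $\mathcal W$ of intensity $A^2$.

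The variable $\Xi^R_{k,z}$ is a function of $(\eta_{k-M},\zeta_{k-M},\dots,\zeta_k)$. By {\bf H3}, for every $h>0$, the noises $\mathcal W^R$ after time $t+h$ are independent of $\ZZ$ and of these noises before time $t$. Letting $h\to0$, we see that they are white noises for the joint filtration. The field $\ZZ$ has a progressively measurable version, being the $L^2$ limit of the continuous adapted fields $\chi_\delta*\ZZ$.

Let $\varphi$ and $\mathcal G_\varphi$ be as in \eqref{Gphi}. The differences in Lemma \ref{l:noise} are orthogonal. So that lemma and \eqref{mild} give
\begin{equation}\label{weak}
\iint Z^\eps\varphi=\int\mathcal G_\varphi(x,0)\,\mathfrak m(dx)+\mathcal W^{\eps,R}(\mathcal G_\varphi Y^\eps)+\mathcal E^\eps,
\end{equation}
where $\limsup_\eps\E|\mathcal E^\eps|^2\le C_\varphi(R^{-1}+\omega(\delta))$.

The function $\mathcal G_\varphi$ is uniformly continuous and vanishes at infinity. Replace $\mathcal G_\varphi Y^\eps$ with a step function on finitely many rational rectangles, using its value at a corner with the earliest time. For a fine partition of a large box, the error is at most $\sigma Y^*$ with $\sigma$ as small as we wish. By \eqref{dec} and \eqref{Y}, this changes $\mathcal W^{\eps,R}(\mathcal G_\varphi Y^\eps)$ by at most $C_{R,\delta}\,\sigma$ in $L^2(\Omega)$.

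The resulting finite sum is a continuous function of $Z^\eps$ and the $\mathcal W^{\eps,R}(\mathbf 1_B)$. Its limit is an elementary It\^o integral. Letting $\eps\to0$ in \eqref{weak} and then refining the partition, we obtain
\[
\E\Big|\iint\ZZ\varphi-\int\mathcal G_\varphi(x,0)\,\mathfrak m(dx)-\iint\mathcal G_\varphi\,(\chi_\delta*\ZZ)\,d\mathcal W^R\Big|^2\le C_\varphi\big(R^{-1}+\omega(\delta)\big).
\]
Now let $\delta\to0$ and $R\to\infty$. By It\^o's isometry and the density of the test functions,
\[
\ZZ(\cdot,t)=e^{t\Theta\partial_x^2}\mathfrak m+\int_0^te^{(t-r)\Theta\partial_x^2}\big(\ZZ(\cdot,r)\,d\mathcal W(\cdot,r)\big)
\]
in $L^2(\Omega\times\R\times(0,T))$. For the norm $(\int_0^Te^{-\alpha t}\E\|\cdot\|_{L^2}^2dt)^{1/2}$, the stochastic convolution has operator norm $O(\alpha^{-1/4})$. So $\ZZ$ is the limit of the Picard iterations for \eqref{SHE}, and its law does not depend on the subsequence. \qed

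\section{The symmetric case}\label{s:sym}

We keep $d=1$ and add the following condition.
\begin{itemize}
\item[{\bf H6}] The kernel $a(x-y)\Lambda(x,y,s)$ is symmetric in $x$ and $y$. For Equation \eqref{loc}, $\mathsf b=0$.
\end{itemize}
Then $U^*1=1$, so $\Gamma^0_{t,j}=0$. By Lemma \ref{l:sens}, $\gamma^{0,j}$ and $r^0_{t,j}$ vanish, and therefore $A=0$. Put
\[
\gamma'=\partial_\vt\gamma^{\vt,0}\big|_{\vt=0},\qquad A'=\big(\E\,\Xi(\gamma')^2\big)^{1/2}.
\]

\begin{theorem}\label{t:sym}
Assume {\bf H1}--{\bf H6} and let $\kappa=\eps^{1/4}$. Then the conclusion of Theorem \ref{t:tail} holds with $A'$ in place of $A$.
\end{theorem}

For step initial data this describes the solution at distance of order $t^{7/8}$ from the front. For media independent in time this exponent appears in \cite{Par24}.

\begin{proof}
By Cauchy's estimates, the bounds of Lemma \ref{l:sens} gain a factor $|\vt|$, and $\tn{\gamma^{\vt,0}-\vt\gamma'}\le C|\vt|^2$. Let $\Delta'_{k,z}=\varpi_k(z)(\gamma'_{k,z},u_k)_z$. Then \eqref{rep} holds with $\vt\Delta'_{k,z}$ in place of $\Delta_{k,z}$. The right-hand sides of \eqref{rem} and \eqref{var} gain the factor $|\vt|^2=\kappa^2+\theta^2$.

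The integral in \eqref{Sprime} is now at most $C\alpha^{-1/2}(\eps^{-2}+\kappa^2S)+CS$. Since $\kappa^4\alpha^{-1/2}=\alpha_1^{-1/2}$, Lemma \ref{l:apr} holds as stated. Formula \eqref{mild} holds with $\kappa\Delta'_{k,z}$ in place of $\Delta_{k,z}$, and $\eps^2\kappa^2\sum_kb_k\le C\kappa^4/\eps=C$.

In Lemma \ref{l:comp}, the bound $C(1+\xi^2)^{-1}$ acquires the extra term $C\kappa^2\eps$. Its integral over $|\xi|\le\theta_0/\eps$ tends to zero, so the lemma remains valid. The proof of Lemma \ref{l:noise} applies without change to $\Delta'$ and $\Xi^R(\gamma')$. Since $\eps\kappa^2=\eps^{3/2}$, we arrive again at \eqref{weak}, and the rest of the proof is the same.
\end{proof}

\section{Appendix}

Here we prove Lemma \ref{l:K} and show that the limiting noises do not vanish in general.

\begin{proof}[Proof of Lemma \ref{l:K}]
For Equation \eqref{nonloc}, expansion in the number of jumps gives
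\[
e^{-\Lambda^+t}\sum_{j\ge0}\frac{(\Lambda^-t)^j}{j!}a^{*j}(-dy)\le U_{s,s+t}(x,x+dy)\le e^{-\Lambda^-t}\sum_{j\ge0}\frac{(\Lambda^+t)^j}{j!}a^{*j}(-dy).
\]
The upper bound gives the exponential moment in (K1) and the form of $K_1$. The function $a*a$ is continuous and not identically zero. So a high convolution power of it is bounded below on a cube of side $8$ with integer centre, which gives (K2).

For Equation \eqref{loc} the same facts follow from Aronson's bounds \cite{Ar68}. They state that for $t\le1$ the density of $U_{s,s+t}(x,x+dy)$ lies between $ct^{-d/2}e^{-C|y|^2/t}$ and $Ct^{-d/2}e^{-c|y|^2/t}$.

To obtain $K_n$, write $U_{0,n}=U_{n-1,n}\cdots U_{0,1}$. Split each factor into an atom at the starting point and a density, and decompose according to the rightmost factor in which the density is used. The atom of $U_{0,n}$ is at most $e^{-cn}$, and its density is at most
\[
C\sum_{j<n}e^{-cj}\int U_{j+1,n}(x,dx')\,e^{-c|y-x'|}.
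\]
Each integral is bounded both by $1$ and by $Ce^{Cn-c|y-x|}$.

We turn to (K3). For Equation \eqref{nonloc}, conditions {\bf H1} and {\bf H4} give
\[
\E\iint e^{c(|x|+|y|)}a(x-y)|\Lambda-\Lambda'|(x,y,r)\,dx\,dy\le Ce^{Cr}.
\]
Let $L_r$ and $L_r'$ be the two generators. Then (K3) follows from (K1) and Duhamel's formula $U_{s,t}-U'_{s,t}=\int_s^tU_{r,t}(L_r-L'_r)U'_{s,r}\,dr$.

For Equation \eqref{loc}, fix $x$ and let $B$ be the ball of radius $|x|/2$ around it. Outside an event of probability $Ce^{Ct-c|x|}$, the two sets of coefficients agree on $B\times[0,t]$. Then, for continuous $f$ with $|f|\le1$, the function $v=(U_{s,\cdot}-U'_{s,\cdot})f$ is a solution in $B$. It vanishes at time $s$, and $|v|\le2$.

Let $w=U_{s,\cdot}\mathbf 1_{\{|\cdot-x|>|x|/4\}}$. By (K1), both $w(x,t)$ and the values of $1-w$ on $\partial B$ are at most $Ce^{Ct-c|x|}$. If this number is below $\frac12$, the maximum principle gives $|v(x,t)|\le4w(x,t)$. In all cases the expected total variation of $(U_{s,t}-U'_{s,t})(x,\cdot)$ is at most $Ce^{Ct-c|x|}$. The Cauchy--Schwarz inequality and (K1) now give (K3).
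\end{proof}

\begin{prop}\label{p:nonzero}
In Equation \eqref{nonloc} let $\Lambda=1+\varsigma\Lambda_1$, where $|\Lambda_1|\le1$ and $\Lambda_1$ satisfies {\bf H3} and {\bf H4}. As $\varsigma\to0$, in $L^2(\Omega)$,
\[
\varsigma^{-1}\Xi\to\int_0^\infty\!\!\iint a(x-y)\,(y-x)\,\Pi_{0,0}\Lambda_1(x,y,s)\,dy\,dx\,ds .
\]
If $d=1$, $a$ is even and $\Lambda_1$ is symmetric, then $\varsigma^{-1}\Xi(\gamma')$ converges to the same expression with $\frac12(y-x)^2$ in place of $y-x$.
\end{prop}

\begin{proof}
All constants in Section \ref{s:bulk} are uniform for real $|\varsigma|\le\frac12$. For small complex $\varsigma$, the Duhamel expansion around $\varsigma=0$ still gives $U1=1$, the exponential moment in (K1) for $|U|$, and (K3). Moreover $\PP_\vt$ is analytic in $(\vt,\varsigma)$. So \eqref{spec} and Lemma \ref{l:sens} hold with $\varsigma$ as one more analytic parameter.

Let a dot denote the derivative at $\varsigma=0$. Since $\gamma^{0,0}=0$ for $\varsigma=0$, we have
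\[
\gamma^{0,0}/\varsigma\to\dot\gamma=\lim_{n\to\infty}\Pi_{0,0}\dot U^*_{0,n}1
\]
in the norm $\tn\cdot$. For fixed $j$, the function $U_{-j,0}\mathbf x-\mathbf x$ tends uniformly to a constant. By \eqref{XiR}, it follows that $\varsigma^{-1}\Xi\to\int\dot\gamma\,x\,dx$.

Finally, $\dot U_{0,n}=\int_0^n\bar U_{s,n}\dot L_s\bar U_{0,s}\,ds$, where $\bar U$ is the unperturbed convolution semigroup. This semigroup preserves integrals and changes $\mathbf x$ by a constant, which gives the first formula. The second follows in the same way from $\gamma'=-\lim_n\Pi_{0,0}U^*_{0,n}\mathbf x$, after symmetrizing in $x$ and $y$.
\end{proof}

For example, let $\sigma_s(z)=\pm1$ be independent stationary spins flipping at rate one, so that $\int_0^\infty\Pi_{0,0}\sigma_s(0)\,ds\ne0$. For small $\varsigma\ne0$, the choice $\Lambda_1=\sigma_s(\lfloor x\rfloor)\operatorname{sign}(y_1-x_1)$ gives $A\ne0$. The choice $\Lambda_1=\frac12(\sigma_s(\lfloor x\rfloor)+\sigma_s(\lfloor y\rfloor))$ gives $A'\ne0$.

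\end{document}
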